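# Commuting Elliptic Difference Operators with a Complete Set of Meromorphic Eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give closed formulas for commuting difference operators $H_1,\dots,H_n$ in $n$ variables with elliptic coefficients. They depend on a nome $p$, a step $q$ and nine couplings, and they generate the elliptic van Diejen system. We prove that these operators, and the $n$ operators obtained by interchanging $p$ and $q$, have a common orthonormal basis of eigenfunctions. This holds for every $n$, all $0<p,q<1$ and the whole natural range of real couplings. The eigenfunctions are globally meromorphic, with poles on an explicit divisor, and they are analytic deformations of the Koornwinder polynomials. The joint spectrum is generically simple, but not always.

*Key words & Phrases:* elliptic difference operators, joint eigenfunctions, Koornwinder polynomials, modular pairs, integrable quantum systems.

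## 1 Introduction

In [3] van Diejen exhibited commuting difference operators $\hat D_1,\dots,\hat D_n$ with trigonometric coefficients, and proved that the polynomials of Koornwinder [9] are an orthogonal basis of joint eigenfunctions. The algebra behind this result has since been explained by double affine Hecke algebras [14].

These operators are the limit $p\to0$ of a system with elliptic coefficients, which depends on $p$, $q$ and couplings $t,a_1,\dots,a_8$. Its first Hamiltonian was introduced in [2]. Komori and Hikami [6, 7] constructed $n$ commuting operators from solutions of the Yang–Baxter and reflection equations, and Rains [11] recovered them from an elliptic double affine Hecke algebra. Interchanging $p$ and $q$ gives a second family, the modular partner, which commutes with the first.

Much less is known about eigenfunctions, because the triangularity used in [3] is lost when $p\ne0$. For $n=1$, Ruijsenaars [13] obtained an orthonormal basis of joint eigenfunctions of the modular pair from a Hilbert–Schmidt operator. His method needs restrictions on the couplings beyond (1.1) below, and his meromorphy theorem excludes $\log p/\log q\in\{\frac12,1,2\}$. For $n\ge2$, Atai and Noumi [1] found particular eigenfunctions of the first Hamiltonian under constraints on the couplings, and van Diejen and Görbe [4] treated a finite discrete version. For the related system of type $A$, Langmann, Noumi and Shiraishi [10] constructed eigenfunctions as series converging for small $p$, and conjectured their global meromorphy. To our knowledge, no complete set of eigenfunctions was known for the elliptic van Diejen system with $n\ge2$ and general couplings.

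This paper extends the diagonalization theorem of [3] to the elliptic system, for all $n$ and all parameters with
$$0<p,q<1,\qquad pq<t<1,\qquad a_m\in\mathbb R,\quad pq<|a_m|<1,\qquad a_1\cdots a_8>0. \tag{1.1}$$
The bounds say that no zero or pole of the weight function depending on the couplings has reached the torus. The last condition makes the operators real. We show that all $2n$ operators of the modular pair share an orthonormal basis of meromorphic eigenfunctions (Theorem 4.3). No smallness, genericity or balancing condition is imposed.

The proof uses no kernel functions. A quadratic form gives an orthonormal basis depending analytically on $p^{1/2}$. For small $p$ the difference equations continue its members meromorphically to all of $(\mathbb C^*)^n$. An argument of Hartogs type then carries this property to all $p$. The use of Kato–Rellich theory in the nome goes back to Komori and Takemura [8], who treated differential operators.

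Section 2 gives the operators in closed form, in the style of [3]. Their existence and commutativity are known [6, 7, 11]; the formula appears to be new. Section 3 diagonalizes them, Section 4 adds the modular partner and locates the poles, and Section 5 discusses multiplicities. Two technical proofs are placed in appendices.

## 2 The Difference Operators

### 2.1 The Operator $H_r$

Put $\theta(y)=\theta(y;p)=(y;p)_\infty(p/y;p)_\infty$ and $\Gamma(y)=(pq/y;p,q)_\infty/(y;p,q)_\infty$. Then
$$\theta(py)=\theta(1/y)=-\theta(y)/y,\qquad \Gamma(qy)=\theta(y)\Gamma(y),\qquad \Gamma(pq/y)\Gamma(y)=1.$$
An exponent $\pm$ in an argument denotes the product over both signs.

The group $W$ of permutations and inversions acts on $x\in(\mathbb C^*)^n$. The *long* roots are $\pm2e_i$ and the *short* roots are $\pm e_i\pm e_l$. We put $\alpha^\vee=\alpha/2$ for long roots and $\alpha^\vee=\alpha$ for short ones. We write $x^\nu=\prod x_i^{\nu_i}$, $c^\nu x=(c^{\nu_i}x_i)_i$ and $(T^\nu f)(x)=f(q^\nu x)$.

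In this section the parameters are nonzero complex numbers, with $|p|,|q|<1$ and fixed roots $p^{1/2},q^{1/2}$. They are *generic* if $p,q,t,a_1,\dots,a_8$ are multiplicatively independent. We also fix two square roots $\ell_+,\ell_-$ of $a_1\cdots a_8/(pq)^2$, equal or opposite. Let
$$A(y)=\frac{\theta(ty)}{\theta(y)},\qquad v(y)=\frac{\prod_{m=1}^8\theta(a_my)}{\theta(y^2)\theta(qy^2)}.$$
For disjoint index sets $J,K$ and signs $\varepsilon_i$, write $X_i=x_i^{\varepsilon_i}$ and
$$V_{\varepsilon J;K}=\prod_{i\in J}v(X_i)\prod_{i<i'\in J}A(X_iX_{i'})A(qX_iX_{i'})\prod_{i\in J,\,l\in K}A(X_ix_l^{\pm1}).$$

The remaining part of the coefficients needs more notation. Put $b_m=a_m$ for $m\le7$, and
$$(b_8,\eta)=\Big(\frac{pq}{a_8},\ \frac{a_8}{pq\,\ell_+}\Big)\ \text{ if }\ell_+=\ell_-,\qquad (b_8,\eta)=\Big(a_8,\ \frac{-1}{(pq)^{1/2}\ell_+}\Big)\ \text{ if }\ell_+=-\ell_-.$$
In both cases $\eta^2b_1\cdots b_8=pq$. Let
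$$\beta_d=p\eta t^{-d},\qquad N(y)=\prod_{m=1}^8\theta(b_my),\qquad u_d(y)=\frac{N(y)\,\theta(q\beta_dy)}{\theta(y^2)\theta(qy^2)\theta(\beta_d/y)}.$$
The functions $\theta(zy^{\pm1})$ of $y$, with $z\in\mathbb C^*$, span a two-dimensional space $\Theta$. For $0\le r\le n$, choose symmetric functions $G_d(x_1,\dots,x_d)$, $0\le d\le n$, lying in $\Theta$ in each variable, such that
$$G_d=0\ \ (d<n-r),\qquad G_{n-r}=\prod_l\theta(\beta_{n-r-1}x_l^{\pm1}),\qquad G_{d+1}\big|_{x_{d+1}=\beta_d}=N(\beta_d)G_d. \tag{2.1}$$
A solution for $d\ge n-r$ is
$$G_d=\prod_{l=1}^d\theta(\beta_{n-r-1}x_l^{\pm1})\prod_{d'=n-r}^{d-1}\frac{N(\beta_{d'})}{\theta(\beta_{n-r-1}\beta_{d'}^{\pm1})}. \tag{2.2}$$
Put $g_d=G_d/\prod_l\theta(\beta_{d-1}x_l^{\pm1})$. For $S\subset\{1,\dots,n\}$ let
$$U_S=\sum_{\substack{S=I\sqcup K\\ \varepsilon\in\{\pm1\}^I}}(-1)^{|I|}g_{|K|}(x_K)\prod_{i\in I}u_{|K|}(X_i)\prod_{i<i'\in I}A(X_iX_{i'})A\Big(\frac1{qX_iX_{i'}}\Big)\prod_{i\in I,\,l\in K}A(X_ix_l^{\pm1}). \tag{2.3}$$
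With $\varepsilon J=\sum_{i\in J}\varepsilon_ie_i$, the operators are
$$H_r=\sum_{|J|\le r,\ \varepsilon\in\{\pm1\}^J}V_{\varepsilon J;J^c}\,U_{J^c}\,T^{\varepsilon J}. \tag{2.4}$$
Note that $U_{J^c}=1$ if $|J|=r$. In particular $H_0=1$.

*Remarks.* *i.* The kernel of the restriction in (2.1) is spanned by $\prod_l\theta(\beta_dx_l^{\pm1})$. Hence (2.1) determines $H_r$ up to a linear combination of $H_0,\dots,H_{r-1}$.

*ii.* The denominators in (2.2) vanish for special parameters, so in the proofs we use another solution. Take the basis $\vartheta_0(y)=\theta(\mathrm ip^{1/2}y^{\pm1})$, $\vartheta_1(y)=\theta(p^{1/2}y^{\pm1})$ of $\Theta$. Let $c_{d,k}$ be the coefficient in $G_d$ of a product of $k$ factors $\vartheta_1$ and $d-k$ factors $\vartheta_0$. The recursion in (2.1) reads
$$\vartheta_0(\beta_d)c_{d+1,k}+\vartheta_1(\beta_d)c_{d+1,k+1}=N(\beta_d)c_{d,k}.$$
For $d\ge n-r$ we solve it with $c_{d+1,d+1}=0$. This solution is holomorphic in the parameters where all $\vartheta_0(\beta_d)\ne0$, which includes the range (1.1). In that range $H_r$ is real: it commutes with $f\mapsto f^*$, where $f^*(x)=\overline{f(\bar x)}$.

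*iii.* For $\ell_+=\ell_-$ the operator $H_1$ is, up to an additive constant, the Hamiltonian of [2] in the gauge of [1, 13]. The case $\ell_+=-\ell_-$ is included for the sake of Section 2.4. The products of $A$'s in (2.3) are modelled on [2].

### 2.2 Residues

In this subsection the parameters are generic. A *wall* of *level* $k$ is a hypersurface $x^\alpha=p^jq^k$, with $\alpha$ a root and $j,k\in\mathbb Z$. For long $\alpha$, the two components $x^{\alpha/2}=\omega p^{j/2}q^{k/2}$, $\omega=\pm1$, count as separate walls.

**Lemma 2.1 (poles of $U_S$).** *The function $U_S$ is invariant under permutations, inversions and $p$-shifts of its variables. Its poles are simple and lie on walls of level $\pm1$. Moreover:*

1. *$U_S+(\ell_\omega t^{|S|-1})^jV_{\{1\};S\setminus\{1\}}U_{S\setminus\{1\}}$ is regular along $x_1=\omega p^{j/2}q^{-1/2}$, for $j=0,1$;*
2. *$U_S+V_{\{1,2\};S\setminus\{1,2\}}U_{S\setminus\{1,2\}}$ is regular along $x_1x_2=q^{-1}$.*

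Here $1\in S$, respectively $1,2\in S$, and omitted signs are $+1$. The proof is in Appendix A. Since generic parameters are dense, $U_S\prod_\alpha\theta(qx^\alpha)$ is holomorphic in $x$ and in the parameters, generic or not. For $r=1$ the long roots suffice in this product.

Write $H_r=\sum c_\nu T^\nu$ and $\Lambda=(pq)^2/(t^{2n-2}a_1\cdots a_8)$. Then
$$c_{w\nu}(wx)=c_\nu(x)\quad(w\in W),\qquad c_\nu(p^\mu x)=\Lambda^{\langle\mu,\nu\rangle}c_\nu(x)\quad(\mu\in\mathbb Z^n). \tag{2.5}$$
To a wall we attach the number $\chi_k=(t^{n-1}\ell_\omega)^{jk}$ if $\alpha$ is long, and $\chi_k=\Lambda^{-jk}$ if $\alpha$ is short. The *wall condition* on a function $f$ is
$$f(x)=\chi_k\,f(q^{-k\alpha^\vee}x)\qquad\text{on the wall }x^\alpha=p^jq^k. \tag{2.6}$$

Following the viewpoint of [11], we express residue relations as the preservation of spaces of germs. Fix $\alpha$, $j$ and $\omega$, and take the $q^{\mathbb Z^n}$-orbit $O$ of a very general point of a corresponding wall. Then $O$ meets only walls with these $\alpha,j,\omega$, and it avoids the zeros of all $q$-shifts of the numerators of the $V$'s. Each point of $O$ has a level $k$.

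Let $\mathcal O$ be the space of families of holomorphic germs at the points of $O$. The reflection $\sigma(x)=(p^j/x^\alpha)^{\alpha^\vee}x$ permutes $O$ and reverses levels. Near a point of level $k$ put
$$\delta=\log(x^\alpha/p^jq^k),\qquad (\iota f)(x)=\chi_kf(\sigma x).$$
Let $\mathcal O^+$ be the fixed space of the involution $\iota$. Since $\iota\delta=-\delta\iota$, the families satisfying (2.6) form the space $\mathcal N=\mathcal O^+\oplus\delta\mathcal O^+$.

**Lemma 2.2.** *An operator $D=\sum c_\nu T^\nu$ with meromorphic coefficients satisfying (2.5) commutes with $\iota$ and $\delta$. It preserves $\mathcal O^+$ if and only if, for all $\nu$ and at each point of $O$, of level $k$ say,*
$$\delta c_\nu\ \text{ and }\ \chi_{k'}c_\nu+c_{\nu'}\ \text{ are holomorphic},\qquad k'=k+\langle\alpha,\nu\rangle,\quad\nu'=\nu-k'\alpha^\vee. \tag{2.7}$$

*Proof.* The family $\delta$ is invariant under $q$-shifts. Commutation with $\iota$ follows from
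$$c_{s_\alpha\nu}(\sigma x)=\Lambda^{-j\langle\alpha^\vee,\nu\rangle}c_\nu(x),\qquad \chi_{k'}=\Lambda^{-j\langle\alpha^\vee,\nu\rangle}\chi_k. \tag{2.8}$$
Let $f\in\mathcal O^+$, $g=T^{\nu'}f$ and $\sigma_k=q^{k\alpha^\vee}\sigma$. If $k'\ne0$, the terms $\nu,\nu'$ contribute $\chi_{k'}c_\nu\,g\circ\sigma_k+c_{\nu'}g$ to $Df$. The germ $g$ is arbitrary, and independent of the germs in the other terms. Taking $g=1$ and $g=\delta$ gives (2.7). The converse holds because $\delta$ divides $g\circ\sigma_k-g$. If $k'=0$, there is a single term $c_\nu g$ with $g$ invariant under $\sigma_k$, and (2.7) says that $c_\nu$ is holomorphic. $\square$

**Proposition 2.3 (local invariance).** *The operator $H_r$ preserves $\mathcal O^+$ and $\mathcal N$.*

*Proof.* Its coefficients have simple poles, on walls with $|k|\le1$. For $k=0$, (2.7) follows from (2.8). The case $k=1$ becomes $k=-1$ on replacing $(\alpha,j)$ by $(-\alpha,-j)$. By (2.5), condition (2.7) is invariant under $W$ and under $p$-shifts. So only the walls of Lemma 2.1 remain.

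Let $B=\{1\}$ or $B=\{1,2\}$ accordingly. The singular coefficients come in pairs $\nu'=\varepsilon J$, $\nu=\nu'+\sum_{l\in B}e_l$, with $B\subset S=J^c$. We have
$$c_{\nu'}=V_{\varepsilon J;S}U_S,\qquad c_\nu=V_{\varepsilon J;S}V_{B;S\setminus B}U_{S\setminus B}\prod_{i\in J,\,l\in B}\frac{A(qX_ix_l)}{A(X_i/x_l)}.$$
On the wall the last product equals $t^{-j|J|}$ in the first case and $1$ in the second. Lemma 2.1 now gives (2.7). $\square$

### 2.3 Commutativity

Put $\gamma_0(y)=\prod_m\Gamma(a_my)/\Gamma(y^2)$ and $\gamma_1(y)=\Gamma(ty)/\Gamma(y)$. The weight function is
$$\Delta(x)=\prod_i\gamma_0(x_i^{\pm1})\prod_{\alpha\text{ short}}\gamma_1(x^\alpha).$$
For $\nu\in\mathbb Z^n$ let
$$V_\nu=\prod_{\gamma=\pm e_i}\ \prod_{0\le l<\langle\gamma,\nu\rangle}v(q^lx^\gamma)\prod_{\gamma\text{ short}}\ \prod_{0\le l<\langle\gamma,\nu\rangle}A(q^lx^\gamma),$$
so that $V_{\varepsilon J}=V_{\varepsilon J;J^c}$. Since $\gamma_0(qy)=v(y)\gamma_0(y)$ and $\gamma_1(qy)=A(y)\gamma_1(y)$,
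$$(V_\nu\Delta)(q^{-\nu}x)=(V_{-\nu}\Delta)(x). \tag{2.9}$$
Let $\tilde H_r$ be $H_r$ with $p$ and $q$ interchanged, keeping $t,a_m,\ell_\pm$ fixed.

**Theorem 2.4 (commutativity).** *The operators $H_1,\dots,H_n,\tilde H_1,\dots,\tilde H_n$ commute pairwise.*

*Proof.* By (2.5) and the symmetry of $\Lambda$ in $p,q$, each term of $H_r$ commutes with each term of $\tilde H_{r'}$.

For $C=[H_r,H_{r'}]$ we may assume the parameters generic. Suppose $C\ne0$. Let $c_\mu T^\mu$ be a nonzero term of $C$ with $\mu$ dominant and of maximal Euclidean length. We claim that $c_\mu/V_\mu$ is constant.

The poles of $c_\mu$ lie on walls, and $C$ satisfies (2.7) by Proposition 2.3. Orient $\alpha$ so that $\langle\alpha,\mu\rangle\ge0$. A pole at level $k$ is simple, and it requires $k'\ne0$ and $c_{\mu'}\ne0$. Since $|\mu'|^2=|\mu|^2+kk'|\alpha^\vee|^2$, this forces $-\langle\alpha,\mu\rangle<k\le0$. These walls are poles of $V_\mu$.

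Next, $c_\mu$ is a sum of products containing $V_\nu(x)V_{\mu-\nu}(q^\nu x)$. If $0\le l<\langle\gamma,\mu\rangle$, then either $l<\langle\gamma,\nu\rangle$, or $0\le l-\langle\gamma,\nu\rangle<\langle\gamma,\mu-\nu\rangle$. So each product vanishes on the zeros of $V_\mu$, which are simple.

Thus $c_\mu/V_\mu$ is holomorphic. It is $p$-periodic by (2.5), because $V_\mu$ is a product of shifts of the functions $V_{e_1+\dots+e_i}$. Hence $c_\mu=\kappa V_\mu$ with $\kappa$ constant, and $W$-invariance gives $c_{-\mu}=\kappa V_{-\mu}$.

By (2.9), the anti-automorphism $(cT^\nu)^\dagger=\Delta^{-1}T^{-\nu}c\Delta$ fixes every $H_r$. So $C^\dagger=-C$, which gives $c_{-\mu}=-\kappa V_{-\mu}$. Hence $\kappa=0$, a contradiction. $\square$

### 2.4 Gauge Symmetries

Let
$$P(x)=\prod_{i,m}(pq\,x_i^{\pm1}/a_m;p,q)_\infty\prod_{\alpha\text{ short}}(pq\,x^\alpha/t;p,q)_\infty.$$
Consider one of the following substitutions, each with its gauge function $G$. For $H_1$, compare [1].

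- $a_m'=pq/a_m$ for one $m$, and $\ell'_\omega=-\omega(pq)^{1/2}\ell_\omega/a_m$. Here $G=\prod_i\Gamma(a_mx_i^{\pm1})$.
- $t'=pq/t$. Here $G=\prod_{\alpha\text{ short}}\Gamma(tx^\alpha)$.

**Proposition 2.5 (gauge symmetry).** *One has $\Delta=G^2\Delta'$, $P=GP'$ and*
$$GH_rG^{-1}\in H'_r+\operatorname{span}(H'_0,\dots,H'_{r-1}).$$
*The same holds for $\tilde H_r$.*

*Proof.* The identities for $\Gamma$ give the first two formulas, and also $GV_\nu T^\nu G^{-1}=V'_\nu T^\nu$.

The two relations of Lemma 2.1 are unchanged by the substitution. Indeed, on the first wall $\ell_\omega^j\prod_m\theta(a_mx_1)$ and $t^jA(x_1x_l^{\pm1})$ are unchanged. On the second wall, so are $v(x_1)v(x_2)$, $\theta(t)\theta(t/q)$ and $A(x_1x_l^{\pm1})A(x_2x_l^{\pm1})$.

If a family with the properties in Lemma 2.1 vanishes for $|S|<d$, then for $|S|=d$ it is holomorphic and periodic, hence constant. So every such family is a triangular combination of those belonging to $H_0',\dots,H'_n$. The coefficients are holomorphic in the parameters, so the identity extends to non-generic values. Finally, both substitutions are symmetric in $p,q$. $\square$

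## 3 Diagonalization of $H_1,\dots,H_n$

Assume (1.1) from now on. Let $\mathcal H$ be the space of $W$-invariant functions in $L^2(\mathbb T,\Delta\,dx)$, where $\mathbb T=\{|x_i|=1\}$. Let $\mathcal A$ be the space of $W$-invariant Laurent polynomials, and $\mathcal A_L$ the subspace of degree at most $L$ in each variable. Let $\mathcal P^+$ be the set of partitions with at most $n$ parts. We write $y_i=\log|x_i|/\log q$ and $\Omega_\rho=\{x:|y|<\rho\}$, with the Euclidean norm.

### 3.1 Paths to the Koornwinder Polynomials

Call the parameters *reduced* if $p\le q$ and $t,|a_m|>pq^{1/2}$. A *path* is a family of parameters indexed by $s\in[0,s_0]$ such that:

- $p=s^2$, $q$ is fixed, and the parameters are reduced for $s>0$, with $\ell_\pm$ continuous;
- $t,a_1,\dots,a_4,a_5/s,\dots,a_8/s$ are real-analytic and nonzero on $[0,s_0]$;
- $t(0)<1$ and $|a_m(0)|<1$.

Every reduced point ends a path: keep $t,a_1,\dots,a_4$ fixed and take $a_5,\dots,a_8$ proportional to $s$. Fix a path. At $s=0$, $\Delta$ is Koornwinder's weight with parameters $q,t,a_1,\dots,a_4$. We write $\langle\cdot,\cdot\rangle_s$ for the inner product.

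**Lemma 3.1 (expansion).** *Given $\rho$, let $s$ be complex and small. Then $H_r$ maps $W$-invariant holomorphic functions on $\Omega_{\rho+\sqrt n}$ to holomorphic functions on $\Omega_\rho$, and it depends holomorphically on $s$. Its Taylor coefficients $H_{r,k}$ at $s=0$ map $\mathcal A_L$ into $\mathcal A_{L+k}$.*

*Proof.* The function $\beta_d/s$ is analytic and nonzero at $s=0$, where $\vartheta_0(\beta_d)$ takes the value $1+(s/\beta_d)^2>0$. Also
$$\theta(\beta_d y^{\pm1})=\frac{\theta(\beta_d s^{\pm1})}{\vartheta_0(s)}\vartheta_0(y)+\frac{\theta(\beta_d(\mathrm is)^{\pm1})}{\vartheta_1(\mathrm is)}\vartheta_1(y),$$
and the denominators tend to $2$ and $2\mathrm i$. So the $c_{d,k}$ are holomorphic at $s=0$.

For small $s$, the only denominators in (2.4) that vanish on $\Omega_\rho$ are $1-x^\alpha$ and $1-qx^\alpha$. They define walls with $j=0$, for which $W$-invariant functions lie in $\mathcal O^+$. The poles therefore cancel, by Proposition 2.3 and continuity in the parameters.

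By the product formula for $\theta$, the coefficient of $s^k$ in $c_\nu$ is rational in $x$, and it is $O(|x_i|^{k})$ as $x_i\to\infty$. This gives the degree bound. $\square$

**Proposition 3.2 (symmetry).** *Let $0\le p<q$. If $f,g$ are $W$-invariant and holomorphic near $\{q\le|x_i|\le1/q\}$, then $\langle H_rf,g\rangle=\langle f,H_rg\rangle$.*

*Proof.* On $\mathbb T$ we have $\bar g=g^*$. In the term $\nu=\varepsilon J$, the factor $U_{J^c}$ is regular on $\mathbb T$ and independent of $x_J$. Move the contours of all $X_i$, $i\in J$, together from radius $1$ to radius $1/q$.

Throughout, $V_\nu\Delta$ is a product of factors $\gamma_0(y)$ with $q\le|y|\le1$ and $\gamma_1(y)$ with $q^2\le|y|\le1$. These are holomorphic because $p<q$. Now apply (2.9) and the reality of $H_r$. $\square$

**Proposition 3.3 (the case $s=0$).** *At $s=0$ the Koornwinder polynomials $p_\lambda$ are joint eigenfunctions of $H_1,\dots,H_n$. Their joint eigenvalues are distinct, and the eigenvalue of $H_1$ tends to $\infty$ with $\lambda_1$.*

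*Proof.* We follow [3, §3]. At $s=0$ the $g_d$ are constants, and the other factors in (2.4) are rational functions of one monomial, finite at $0$ and $\infty$. As $H_r$ preserves $\mathcal A$, it is triangular in the dominance order. Triangularity and symmetry make $p_\lambda$ an eigenfunction.

Let $x_1\gg\dots\gg x_n\gg1$. The limit of $U_S$ depends only on $|S|$. So the eigenvalue is $t^{-r(r-1)/2}$ times the $r$th elementary symmetric function of $\xi(z_1),\dots,\xi(z_n)$, plus a fixed combination of the lower ones. Here
$$\xi(z)=t^{n-1}(z^{-1}+cz),\qquad z_i=t^{n-i}q^{\lambda_i},\qquad c=a_1a_2a_3a_4/q.$$
The joint eigenvalue therefore determines the multiset $\{\xi(z_i)\}$.

Since $c<1/q$, we have $\xi(z)>\xi(z')$ whenever $z\le q$ and $z<z'\le1$. Suppose $i$ is the first index with $\lambda_i\ne\mu_i$, say $\lambda_i>\mu_i$. Then $\xi(z_i(\lambda))>\xi(z_l(\mu))$ for all $l\ge i$, so the multisets differ. The last claim is clear from the formula. $\square$

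*Note.* Comparing eigenvalues with [3, §3.3] shows that at $s=0$ the operator $H_r$ is a nonzero multiple of $\hat D_r$ plus a combination of $1,\hat D_1,\dots,\hat D_{r-1}$.

### 3.2 A Quadratic Form

Expand $f=\sum c_\lambda\,\mathrm{sp}_\lambda$ in the irreducible characters of $Sp(2n)$. Let $\mathcal F$ be the Hilbert space with $\|f\|_{\mathcal F}^2=\sum q^{-\lambda_1}|c_\lambda|^2$.

On $\mathbb T$, the weight $\Delta$ is $|\mathfrak d_n|^2$ times a positive analytic function of $(x,s)$, where $\mathfrak d_n$ is the Weyl denominator. So the norm of $\mathcal H$ is equivalent to $(\sum|c_\lambda|^2)^{1/2}$, and $\mathcal F$ embeds compactly and densely in $\mathcal H$.

Let $U$ be the shift-free term of $H_1$, and let $x'=(x_2,\dots,x_n)$. Put
$$w(x)=(V_{e_1}\Delta)(q^{-1/2}x_1,x')=\frac{\prod_m\Gamma(q^{1/2}a_mx_1^{\pm1})}{\Gamma(qx_1^{\pm2})}\prod_{l\ge2}\gamma_1(q^{1/2}x_1^{\pm1}x_l^{\pm1})\,\Delta(x'),$$
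$$h_s(f,g)=2n\int_{\mathbb T}f(q^{1/2}x_1,x')\,\overline{g(q^{1/2}x_1,x')}\,w\,dx+\int_{\mathbb T}f\bar g\,U\Delta\,dx.$$
Move the contours in Proposition 3.2 only halfway. For $p<q$, for $f$ as in that proposition and for $g\in\mathcal A$, this gives
$$h_s(f,g)=\langle H_1f,g\rangle_s. \tag{3.1}$$

**Lemma 3.4.** *The forms $h_s$ and $\langle\cdot,\cdot\rangle_s$ are bounded on $\mathcal F$ and extend holomorphically to a complex neighbourhood of $[0,s_0]$. On $[0,s_0]$ they are Hermitian, and there are $C,c>0$ with*
$$h_s(f,f)+C\langle f,f\rangle_s\ge c\|f\|_{\mathcal F}^2.$$

*Proof.* Because the parameters are reduced, $w/|\mathfrak d_{n-1}(x')|^2$ is positive and analytic on $\mathbb T\times[0,s_0]$. So $w$ is comparable to $|\mathfrak d_n(q^{1/2}x_1,x')|^2$. By Weyl's character formula and Parseval's identity, the first integral in $h_s(f,f)$ is comparable to $\|f\|_{\mathcal F}^2$.

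In the second integral, poles of $U$ reach $\mathbb T$ when $p=q$. Put $\tau=p/q$ and write $U\Delta=\Xi(x;s)\prod_i\kappa(x_i^2)$, where
$$\kappa(z)=\frac{(1-z)(1-1/z)}{(1-\tau z)(1-\tau/z)}=\frac2{1+\tau}-\frac{1-\tau}{1+\tau}\sum_{k\ge1}\tau^{k-1}(z^k+z^{-k}).$$
The function $\Xi$ is holomorphic near $\mathbb T\times[0,s_0]$. For small fixed $\epsilon$,
$$\sup_{\Omega_\epsilon}|f|^2\le C'\sum q^{-\lambda_1/2}|c_\lambda|^2.$$
So the Fourier coefficients of $\Xi fg^*$ decay at a fixed exponential rate. Pairing them with those of $\prod_i\kappa(x_i^2)$ continues the integral holomorphically, also across $\tau=1$.

For $g=f$ the result is bounded by a multiple of $\sum q^{-\lambda_1/2}|c_\lambda|^2$. This is at most an arbitrarily small multiple of $\|f\|_{\mathcal F}^2$ plus a multiple of $\langle f,f\rangle_s$. $\square$

We call $f\in\mathcal F$ an *eigenvector* of $h_s$ with eigenvalue $E$ if $h_s(f,g)=E\langle f,g\rangle_s$ for all $g\in\mathcal F$. The following form of Rellich's theorem is proved in Appendix B.

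**Proposition 3.5 (analytic branches).** *There are countably many distinct analytic functions $E(s)$ on $[0,s_0]$ with the following property. Each comes with finitely many eigenvectors $f_1(s),\dots,f_d(s)$ of $h_s$, which are holomorphic $\mathcal F$-valued functions near $[0,s_0]$. For every $s\in[0,s_0]$, the vectors of all branches together form an orthonormal basis of $\mathcal H$.*

### 3.3 Small Nome

Fix a branch $E(s)$ and put $\mathbf f=(f_1,\dots,f_d)$.

**Lemma 3.6.** *For every $\rho$ there is $\epsilon>0$ such that $\mathbf f$ is holomorphic on $\Omega_\rho\times\{|s|<\epsilon\}$. Near $s=0$ one has*
$$H_r\mathbf f=M_r(s)\mathbf f, \tag{3.2}$$
*with commuting holomorphic matrices $M_r(s)$ that are Hermitian for real $s$.*

*Proof.* Write $f_i=\sum s^k\phi_k$. Choose $L$ so that no $p_\mu$ with $\mu_1>L$ has $H_1$-eigenvalue $E(0)$ at $s=0$. We show by induction that $\phi_k\in\mathcal A_{L+k}$.

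Let $\psi(s)=(H_1-E(s))\sum_{l<k}s^l\phi_l$. By Lemma 3.1, its $k$th Taylor coefficient $\psi_k$ lies in $\mathcal A_{L+k}$. The eigenvector equation and (3.1) give $\psi=O(s^k)$ and
$$h_0(\phi_k,g)-E(0)\langle\phi_k,g\rangle_0=-\langle\psi_k,g\rangle_0\qquad(g\in\mathcal A).$$
Take $g=p_\mu$ with $\mu_1>L+k$. Then $\langle\phi_k,p_\mu\rangle_0=0$, which completes the induction.

The norms $\|\phi_k\|_{\mathcal F}$ grow at most exponentially in $k$. By the degree bound, so does $\sup_{\Omega_\rho}|\phi_k|$. This proves the first claim.

For small $s>0$, (3.1) now gives $H_1f_i=Ef_i$. By Lemma 3.1, Theorem 2.4 and (3.1), $H_rf_i$ lies in the eigenspace of $h_s$ for $E(s)$. Outside a countable set of $s$, no other branch takes the value $E(s)$. There (3.2) holds with the entries $\langle H_rf_i,f_l\rangle_s$, which are analytic in $s$. Hence it holds near $s=0$. The remaining claims follow from Theorem 2.4 and Proposition 3.2. $\square$

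### 3.4 Continuation in $x$ and in the Nome

For an integer $M$ put
$$Z_M=\Big(\prod_{|k|\le M}\ \prod_\alpha\theta(q^kx^\alpha)\prod_{\alpha\text{ short}}\theta(tq^kx^\alpha)\prod_{i,m}\theta(a_mq^kx_i^{\pm1})\Big)^M.$$
This is holomorphic in $(x,s)$, and for no fixed $s$ does it vanish identically.

**Proposition 3.7 (meromorphy).** *There is a connected complex neighbourhood $D$ of $[0,s_0]$ with the following property. For every $\rho$, some $Z_M\mathbf f$ is holomorphic on $\Omega_\rho\times D$.*

*Proof.* *Step 1: small $s$.* Let $\varpi_r=e_1+\dots+e_r$, $c=1/(4n^{3/2})$ and $\rho_0=2n/c$. Let $C_r$ be the open convex cone of all $y$ with
$$\langle y,\varpi_r-\nu\rangle>2c|y|\quad\text{for all }\nu=\varepsilon J\ne\varpi_r,\ |J|\le r.$$
For dominant $y$ we have $\langle y,\varpi_r-\nu\rangle\ge y_r-y_{r+1}$, where $y_{n+1}=0$. One of these gaps is at least $4c|y|$. So the $W$-images of the cones cover $\mathbb R^n\setminus\{0\}$. If $y\in C_r$ and $|y|>\rho_0$, then
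$$|y-\varpi_r+\nu|^2<|y|^2-4c|y|+4n<(|y|-c)^2.$$

Fix $\epsilon$ so that Lemma 3.6 holds with $\rho=\rho_0+1$. With $x''=q^{-\varpi_r}x$, equation (3.2) reads
$$V_{\varpi_r}(x'')\,\mathbf f(x)=M_r\mathbf f(x'')-\sum_{\nu\ne\varpi_r}c_\nu(x'')\,\mathbf f(q^\nu x'').$$
Suppose $\mathbf f$ is known on $\Omega_\rho$, with $\rho>\rho_0$. This formula extends it to all $x$ with $y\in C_r$ and $\rho_0<|y|<\rho+c$.

The extensions from the various cones agree. Indeed, each nonempty overlap is connected and meets $\Omega_\rho$. So $\mathbf f$ extends to $\Omega_{\rho+c}$, where (3.2) persists, and the new denominators divide some $Z_M$. By iteration, for every $\rho$ some $Z_M\mathbf f$ is holomorphic on $\Omega_\rho\times\{|s|<\epsilon\}$, with $\epsilon$ independent of $\rho$.

*Step 2: all $s$.* Choose a bounded connected neighbourhood $D'$ of $[0,s_0]$ such that the parameters and the $\mathcal F$-valued function $\mathbf f$ are holomorphic near $\overline{D'}$. Let $D\Subset D'$ be a smaller one, and let $B\subset D$ be a closed disc about $0$ of radius less than $\epsilon$.

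Given $\rho$, take $M$ as in Step 1, and let $\varphi_\mu(s)$, $\mu\in\mathbb Z^n$, be the Fourier coefficients of $Z_Mf_i$ on $\mathbb T$. With $C$ independent of $\mu$,
$$|\varphi_\mu|\le C\ \text{ on }D',\qquad |\varphi_\mu|\le Cq^{(\rho-1)|\mu|}\ \text{ on }B.$$
The two-constants theorem [12, §4.3] provides $\zeta>0$, depending only on $B,D,D'$, such that $\sup_D|\varphi|\le(\sup_B|\varphi|)^\zeta(\sup_{D'}|\varphi|)^{1-\zeta}$ for bounded holomorphic $\varphi$. Hence $|\varphi_\mu|\le Cq^{\zeta(\rho-1)|\mu|}$ on $D$. So $Z_Mf_i$ is holomorphic on $\Omega_{\zeta(\rho-1)}\times D$. Since $\rho$ is arbitrary, the proof is complete. $\square$

**Theorem 3.8 (deformation of the Koornwinder basis).** *For every path there are $W$-invariant functions $F_\lambda(x;s)$, $\lambda\in\mathcal P^+$, meromorphic near $(\mathbb C^*)^n\times[0,s_0]$ and holomorphic near $\mathbb T\times[0,s_0]$, such that:*

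1. *for each $s$ they form an orthonormal basis of $\mathcal H$ consisting of eigenvectors of $h_s$;*
2. *$H_rF_\lambda=E_{r,\lambda}(s)F_\lambda$ for $r=1,\dots,n$, with $E_{r,\lambda}$ real and analytic;*
3. *$F_\lambda(\cdot\,;0)=p_\lambda/\|p_\lambda\|$.*

*For $s$ outside a countable set, the joint eigenvalues are pairwise distinct.*

*Proof.* Consider one branch. By Proposition 3.7, the linear dependence of $H_rf_i$ on $f_1,\dots,f_d$ persists along the path. For each $s$ these $d$ functions are independent. Evaluating at $d$ general points $x$ shows that $M_r$ extends holomorphically along $[0,s_0]$, and that (3.2) continues to hold. The $M_r$ remain commuting and Hermitian.

By Proposition 3.3, some real combination of the $M_r(0)$ has simple spectrum. By Rellich's theorem for Hermitian matrices [5, II §6], the same combination of the $M_r(s)$ has an analytic orthonormal eigenbasis on $[0,s_0]$. Its members are joint eigenvectors near $s=0$, hence everywhere.

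Do this for all branches. At $s=0$ we obtain an orthonormal basis of polynomial joint eigenfunctions. By Proposition 3.3 it is the normalized Koornwinder basis, up to phases, and this fixes the labels. Two joint eigenvalues differ at $s=0$, so they agree for only finitely many $s$. $\square$

## 4 The Modular Partner

### 4.1 An Invariant Space

In this subsection the parameters satisfy (1.1) and are generic. Let $\mathcal M$ be the space of $W$-invariant meromorphic functions $f$ on $(\mathbb C^*)^n$ such that $Pf$ is holomorphic and all wall conditions (2.6) hold.

Let $(\gamma,a)$ stand for $(e_1,a_m)$ or $(e_1+e_2,t)$, and let $Y_{j,k}$ be the hypersurface $x^\gamma=p^jq^k/a$. The zeros of $P$ are simple. Up to $W$, they are the $Y_{j,k}$ with $j,k\ge1$.

**Lemma 4.1 (invariance).** *The operators $H_r$ and $\tilde H_r$ preserve $\mathcal M$.*

*Proof.* Let $f\in\mathcal M$. By Proposition 2.3, $H_rf$ is regular along the walls and satisfies (2.6). Along $Y_{j,k}$ it has at most a simple pole, and none if $j\le0$. If $k\le0$, then $T^\nu f$ can have a pole there only if $k+\langle\gamma,\nu\rangle\ge1$. In that case $V_\nu$ contains the factor $\theta(aq^{-k}x^\gamma)$, which cancels it.

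On the wall $x^\alpha=p^jq^k$ one has $q^{-k\alpha^\vee}x=s_\alpha(p^{-j\alpha^\vee}x)$. So $\mathcal M$ is unchanged when $p$ and $q$ are interchanged, and $\tilde H_r$ preserves it too. $\square$

**Lemma 4.2 (location of the poles).** *Let $F$ be a $W$-invariant meromorphic joint eigenfunction of $H_1,\dots,H_n$ on $(\mathbb C^*)^n$. Suppose that $F$ is holomorphic on $\Omega_6$ and that its poles lie among the zeros of the $Z_M$. Then $F\in\mathcal M$.*

*Proof.* Up to $W$, a polar hypersurface has the form $x^\gamma=c$, with $\gamma\in\{e_1,e_1+e_2\}$ and $|c|\le q^6$. Let $r=\langle\gamma,\gamma\rangle$, and let $E$ be the eigenvalue of $H_r$. In
$$V_\gamma T^\gamma F=EF-\sum_{\nu\ne\gamma}c_\nu T^\nu F, \tag{4.1}$$
every $\nu$ on the right has $\langle\gamma,\nu\rangle<r$. So (4.1), taken along $x^\gamma=cq^{-r}$, controls the pole at $c$ by those at $cq^{-1},\dots,cq^{-2r}$. We argue by induction, starting from the hypersurfaces that meet $\Omega_6$. A first pole can arise only on some $Y_{j,k}$ or on a wall.

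*The hypersurfaces $Y_{j,k}$.* The factor $V_\gamma$ in (4.1) vanishes only if $1\le k\le r$, and then to first order. As $|c|\le q^6$, this requires $j\ge1$. For these $k$ the right side is regular, by the cancellation seen in Lemma 4.1. So the poles are at most simple, and they occur only for $j,k\ge1$.

*The walls.* Here $\alpha=2e_1$ or $\alpha=e_1+e_2$, and $T^\gamma$ raises the level by $2$. To reach level $k$ we use (4.1) at level $k-2$. Unless $k\in\{1,2,3\}$, the coefficients are regular there and $V_\gamma$ is nonzero. Hence $F$ is regular along all walls with $p^jq^k\le1$ for which $j\le0$ or $k\le0$. By $W$-invariance, it is regular along all walls with $j=0$, and along all walls with $j\ge1$, $k\le0$. For $j=0$, (2.6) is a consequence of $W$-invariance.

Now let $j\ge1$, and view $F$ as a family of meromorphic germs on an orbit $O$. We show by induction on $k\ge1$ that some $g\in\mathcal N$ agrees with $F$ at all levels below $k$. For $k=1$, extend $F$ from the negative levels by $\iota$, and keep it at level $0$.

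Given such a $g$, the family $\psi=(H_r-E)(F-g)=-(H_r-E)g$ lies in $\mathcal N$. It vanishes at levels below $k-2$. At level $k-2$ it equals $V_\gamma T^\gamma(F-g)$.

- If $k\le2$, then $V_\gamma$ is $\delta^{-1}$ times a unit there, and $\psi$ is holomorphic.
- If $k\ge3$, then $V_\gamma$ is a unit. Also $\delta$ divides $\psi$, by (2.6), since $\psi=0$ at level $2-k$.

In both cases $F-g$ is holomorphic and divisible by $\delta$ at level $k$. Adding these germs to $g$ gives again an element of $\mathcal N$, which completes the induction. So $F\in\mathcal N$. The case $j\le-1$ follows by $W$-invariance. $\square$

### 4.2 Joint Diagonalization

**Theorem 4.3 (eigenfunctions).** *Let $n\ge1$, let the parameters satisfy (1.1), and choose $\ell_\pm$ arbitrarily. Then $\mathcal H$ has an orthonormal basis $\{F_\lambda\}_{\lambda\in\mathcal P^+}$ of $W$-invariant meromorphic functions such that $PF_\lambda$ is holomorphic on $(\mathbb C^*)^n$ and*
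$$H_rF_\lambda=E_{r,\lambda}F_\lambda,\qquad \tilde H_rF_\lambda=\tilde E_{r,\lambda}F_\lambda\qquad(r=1,\dots,n),$$
*with real eigenvalues. If the parameters are reduced, the functions $F_\lambda(\cdot\,;s_0)$ of Theorem 3.8 form such a basis, for every path ending at these parameters.*

*Proof.* The statement is symmetric in $p$ and $q$, so let $p\le q$. The gauge functions of Section 2.4 define unitary maps. By Proposition 2.5 we may therefore assume $t,|a_m|\ge(pq)^{1/2}$. The parameters are then reduced.

Take a path ending there. Multiply the nine couplings by $\exp(\kappa_ms(s_0-s))$, where $\kappa_0,\dots,\kappa_8$ are small and linearly independent over $\mathbb Q$. This gives a path with the same ends, along which no multiplicative relation holds identically. Call $s$ *good* if the parameters are generic and the joint eigenvalues of Theorem 3.8 are distinct. All but countably many $s$ are good.

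Fix $\lambda$ and let $s$ be small and good. By Lemma 3.6, Proposition 3.7 and Lemma 4.2, $F_\lambda\in\mathcal M$. Hence $\tilde H_rF_\lambda\in\mathcal M$. For small $s$ the function $P$ has no zeros near $\{q\le|x_i|\le1/q\}$, so (3.1) applies to $\tilde H_rF_\lambda$.

By Theorem 2.4, this function satisfies the same $n$ equations as $F_\lambda$. It therefore lies in an eigenspace of $h_s$, so it is a finite combination of the $F_\mu$. As the joint eigenvalues are distinct, it is a multiple of $F_\lambda$. The same reasoning applies to $F_\lambda^*$, so the eigenvalue of $\tilde H_r$ is real.

The quotient $\tilde H_rF_\lambda/F_\lambda$ is meromorphic in $(x,s)$ near $(\mathbb C^*)^n\times(0,s_0]$. It is a real constant for uncountably many $s$, hence for all $s\in(0,s_0]$.

Likewise, a polar component of $PF_\lambda$ would be a zero of some $Z_M$, of the form $x^\gamma=c(s)$. It would produce a pole for all but countably many $s$. This is excluded for small good $s$, so $PF_\lambda$ is holomorphic for all $s$. Taking $s=s_0$ proves the first assertion.

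It follows that at every reduced point the eigenspaces of $h$ are stable under the $\tilde H_r$, and that $Pf$ is holomorphic for their elements $f$. Along an arbitrary path, $F_\lambda$ is thus an eigenfunction of $\tilde H_r$, with real eigenvalue, whenever the joint eigenvalues are distinct. By analyticity this holds for all $s>0$. $\square$

**Corollary 4.4 (self-adjointness).** *Every real polynomial in $H_1,\dots,H_n,\tilde H_1,\dots,\tilde H_n$ is essentially self-adjoint on the span of the $F_\lambda$, and the closures have commuting spectral projections. For reduced parameters with $p<q$, the closure of $H_1$ is the Friedrichs extension of $H_1$ on $\mathcal A$.*

*Proof.* These operators are real and diagonal in an orthonormal basis. The last claim follows from (3.1), Lemma 3.4 and the density of $\mathcal A$ in $\mathcal F$. $\square$

*Note.* For reduced parameters, the span of the $F_\lambda$ is the sum of the eigenspaces of $h$. So it does not depend on the path.

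## 5 Multiplicities

In [3] the joint eigenvalues always separate the eigenfunctions. In Theorem 3.8 they do so outside a countable set. The exception cannot be removed.

**Proposition 5.1 (degeneracy).** *Let the parameters be reduced, with $t^{2n-2}a_1\cdots a_8=q^2$ and $\ell_\pm=1/(pt^{n-1})$. Then some joint eigenvalue of $H_1,\dots,H_n$ has multiplicity at least $n+1$. For $p=q$ the same holds for all $2n$ operators.*

An example is $t=a_1=\dots=a_8=q^{1/(n+3)}$, with any $p\le q$.

*Proof.* The functions $\Phi_z=\prod_i\theta(zx_i^{\pm1};q)$, $z\in\mathbb C^*$, span a space of dimension $n+1$. We have $T^\nu\Phi_z=q^{-|\nu|^2}x^{-2\nu}\Phi_z$ and $\Lambda=p^2$. So $\Phi_z$ satisfies (2.6), and $H_r\Phi_z/\Phi_z$ is $p$-periodic and independent of $z$.

If $\log p/\log q$ is irrational, (2.7) holds by continuity in the couplings. Then $H_r\Phi_z$ is holomorphic for every $z$. Hence the quotient is holomorphic, and therefore constant. By continuity in $p$, it is constant for all $p$.

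By (3.1), and by continuity if $p=q$, the $\Phi_z$ lie in one eigenspace of $h$. So they are combinations of basis functions $F_\lambda$ with one and the same joint eigenvalue. For $p=q$ we have $\tilde H_r=H_r$. $\square$

*Remarks.* *i.* We do not know whether the $2n$ operators always have simple joint spectrum when $n\ge2$ and $\log p/\log q$ is irrational.

*ii.* In contrast with [3], the eigenvalues are not obtained in closed form. Nor do we extend to $n\ge2$ the invariance of the spectrum under the Weyl group of $E_8$, proved for $n=1$ in [13].

## Appendix A: The Poles of $U_S$

We prove Lemma 2.1. Put $\phi_d=u_d/v$. The functional equations of $\theta$ and the relation $\eta^2b_1\cdots b_8=pq$ give
$$u_d(py)=t^{2d}u_d(y),\qquad A(py)=A(y)/t, \tag{A.1}$$
$$u_d(y)\,A\big(1/(q\beta_dy)\big)=u_{d+1}(y)\,A(y/\beta_d), \tag{A.2}$$
$$\phi_d(y)\,\phi_d\big(1/(qy)\big)=1,\qquad \phi_d(\omega p^{j/2}q^{-1/2})=(\ell_\omega t^d)^j\quad(j=0,1). \tag{A.3}$$
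For (A.3), note that $\phi_d(y)$ equals $\theta(q\beta_dy)/\theta(\beta_d/y)$, multiplied by $\theta(a_8/(qy))/\theta(a_8y)$ when $\ell_+=\ell_-$.

By (A.1), every term of (2.3) is $p$-periodic. The sum is invariant under permutations and inversions. The terms have simple poles, on walls of level $0,\pm1$ and at $x_i\in\beta_d^{\pm1}p^{\mathbb Z}$. There are four types to consider.

*Type I: walls of level $0$.* Such a wall is fixed by a reflection that leaves $U_S$ invariant. So the residue vanishes.

*Type II: $x_1=\beta_d$.* Let $S\setminus\{1\}=I\sqcup K$ with $|K|=d$, and fix the signs on $I$. Two terms are singular. In one, the index $1$ is added to $I$ with sign $+$. In the other, it is added to $K$. They carry opposite signs. By (2.1) and $t\beta_d=\beta_{d-1}$, the functions
$$u_d(x_1)\prod_{l\in K}A(x_1x_l^{\pm1})\,g_d(x_K)\qquad\text{and}\qquad g_{d+1}(x_K,x_1)$$
have the same residue. The remaining factors agree at $x_1=\beta_d$, by (A.2) with $y=X_i$, $i\in I$. So the poles cancel in pairs.

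*Type III: $x_1=\omega p^{j/2}q^{-1/2}$.* The singular terms have $1\in I$ and $\varepsilon_1=+1$. On this wall $A(1/(qx_1X_i))=t^jA(x_1/X_i)$. By (A.3), such a term has the same residue as the corresponding term of $U_{S\setminus\{1\}}$ multiplied by
$$-(\ell_\omega t^{|K|})^j\,t^{j(|I|-1)}\,V_{\{1\};S\setminus\{1\}}.$$
Since $|I|+|K|=|S|$, this is the first relation.

*Type IV: $x_1x_2=q^{-1}$.* The singular terms have $1,2\in I$ and $\varepsilon_1=\varepsilon_2=+1$. On this wall $u_d(x_1)u_d(x_2)=v(x_1)v(x_2)$, by (A.3). The factors joining $1,2$ to any other index $l$ become $A(x_1x_l^{\pm1})A(x_2x_l^{\pm1})$. Finally, $A(1/(qx_1x_2))$ and $A(qx_1x_2)$ have opposite residues. This is the second relation. $\square$

## Appendix B: Analytic Branches of Eigenvectors

We prove Proposition 3.5. Let $\mathsf A_s$ and $\mathsf B_s$ be the operators on $\mathcal F$ that represent $h_s+C\langle\cdot,\cdot\rangle_s$ and $\langle\cdot,\cdot\rangle_s$. By Lemma 3.4, the family $\mathsf A_s^{-1/2}\mathsf B_s\mathsf A_s^{-1/2}$ is holomorphic near $[0,s_0]$. On this interval it is compact, positive and injective. Its eigenvalues are the numbers $1/(E+C)$, and $\mathsf A_s^{-1/2}$ maps its eigenvectors to those of $h_s$. In particular, the latter are complete in $\mathcal F$, hence in $\mathcal H$.

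We use the local form of Rellich's theorem [5, VII §3]. An isolated eigenvalue of finite multiplicity of a self-adjoint holomorphic family splits locally into holomorphic eigenvalues, with holomorphic eigenprojections.

Along such a local branch, with $\langle f,f\rangle_s=1$,
$$E'=(\partial_sh_s)(f,f)-E\,(\partial_s\langle\cdot,\cdot\rangle_s)(f,f).$$
Lemma 3.4 and the boundedness of $\partial_s\log\Delta$ give $|E'|\le C'(E+C)$. So a branch has a finite limit at each end of its interval of definition. This limit is an eigenvalue, and the local theorem continues the branch past it.

Thus every eigenvalue, at every $s$, lies on a branch defined on all of $[0,s_0]$. Its eigenprojection is holomorphic, of constant finite rank. Such a projection has a holomorphic frame that is orthonormal for real $s$ [5, II §6.2, VII §3]. Applying $(E+C)^{1/2}\mathsf A_s^{-1/2}$ to these frames gives the required vectors. $\square$
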